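\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\rr}{\mathbf r}
\newcommand{\uu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\mn}[1]{\|#1\|_{\mathcal M}}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Rearranged trigonometric systems and $UMD$]
{Rearranged trigonometric systems, discontinuous multipliers and the $UMD$ property}
\author{Claude}
\date{Autonomous unpublished manuscript}

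\begin{document}

\begin{abstract}
Suppose that the Fourier series of all functions in $L_p(G;X)$ converge in norm
for some enumeration of the characters of some infinite compact metrizable
abelian group $G$. We show that $X$ must be a $UMD$ space. Unless $L_p(X)$ is
isomorphic to a Hilbert space, every rearrangement of the trigonometric system
has basis constant at least the norm of the Riesz projection.

We also prove that $X$ fails the $UMD$ property exactly when all Fourier
multipliers of $L_p(\R^d;X)$ are continuous. For such spaces, every idempotent
multiplier on a discrete group is periodic up to a set of density zero.

On $\R^d$, half-spaces have the least norm among all nontrivial idempotent
multipliers, for every $X$.
\end{abstract}

\maketitle

\section{Introduction}

Each of the theorems that connect the $UMD$ property with Fourier series refers
to one fixed enumeration of an orthonormal system. In the usual order, the
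trigonometric series of all $f\in L_p(\T;X)$ converge in norm exactly when $X$
is a $UMD$ space \cite{Bou,Bur}. Wenzel \cite{Wen94} showed that the norms of
the partial sum operators are uniformly equivalent to four other sequences of
ideal norms, made from sines and cosines. Similar characterizations hold for the
Walsh--Paley system \cite{Wen93} and for Vilenkin systems \cite{ChH,CPSW}. The
monograph \cite{PW} studies in general which class of spaces an orthonormal
system determines.

These results do not say whether the $UMD$ property belongs to the system or
only to its enumeration. A rearrangement need not contain any long piece of the
usual order: the positive integers can be listed without a monotone arithmetic
progression of length five \cite{DEGS}. The same question arises for Fourier
multipliers. The $UMD$ property is known to be necessary for the Hilbert
transform \cite{Bou}, for imaginary powers of the Laplacian \cite{Gue}, and for
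nonconstant smooth homogeneous symbols \cite{GMS}; see also \cite{CaH}. All these
symbols behave regularly under dilations.

We prove that neither the enumeration nor the form of the symbol matters. One
discontinuity of one multiplier forces the $UMD$ property, and so does mean
convergence in any one enumeration. In particular, $X$ is a $UMD$ space if and
only if there are a bijection $\sigma:\N\to\Z$ and a constant $c$ such that
\[
 \int_{-\pi}^{\pi}\Big\|\sum_{k=1}^{m}x_ke^{i\sigma(k)t}\Big\|^2dt\le
 c^2\int_{-\pi}^{\pi}\Big\|\sum_{k=1}^{n}x_ke^{i\sigma(k)t}\Big\|^2dt
\]
for all $m\le n$ and $x_1,\dots,x_n\in X$. The results are quantitative, and to
our knowledge the lower bounds are new even for scalar functions. The nearest
scalar result that we know is due to Lebedev and Olevskii \cite{LO}: a set whose
indicator is a multiplier of $L_p(\R^d)$, $p\ne2$, is open up to a null set.

The passage from multipliers to martingales through widely separated frequencies
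is Bourgain's \cite{Bou}, as developed in \cite{GMS}. We use only the first
harmonic at each scale, which removes every assumption on the symbol. The higher
harmonics are then recovered by analytic martingales, in the manner of Edgar
\cite{Edg}; compare \cite{OY}. For rearrangements we pass to limits of sets on
varying groups, similar to those of Szegedy \cite{Sze}, and iterate a density
argument on progressions.

\section{Multiplier norms}

Throughout, $X\neq\{0\}$ is a complex Banach space and $1<p<\infty$. We call
$(p,X)$ \emph{non-Hilbertian} if $p\ne2$ or $X$ is not isomorphic to a Hilbert
space. For vector-valued analysis we refer to \cite{HNVW}, and for locally
compact abelian groups to \cite{Rud}.

Let $\Gamma$ be an abelian group. Its compact dual $G$ carries the Haar
probability measure.

\begin{definition}
For $m:\Gamma\to\C$, let $\mn m$ be the least $c\in[0,\infty]$ such that
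\begin{equation}\label{norm}
 \Big\|\sum_\gamma m(\gamma)x_\gamma\,\gamma\Big\|_{L_p(G;X)}\le
 c\,\Big\|\sum_\gamma x_\gamma\,\gamma\Big\|_{L_p(G;X)}
\end{equation}
for all finitely supported families $(x_\gamma)$ in $X$. If $\mn m<\infty$, then
$m$ is a \emph{multiplier}, and $T_m$ denotes the associated operator.
\end{definition}

Clearly $\sup|m|\le\mn m$. For $p=2$ and a finite set $A$, the number
$\mn{\one_A}$ is the ideal norm $\boldsymbol\delta(X|A,A)$ of \cite{Wen94}.

A \emph{mean} on a set $\Omega$ is a positive functional $\nu$ on
$\ell_\infty(\Omega)$ with $\nu[1]=1$. We write $\nu_\omega[v(\omega)]$ for its
value at $v$. Every mean is a weak$^*$ limit of finitely supported probabilities.
An \emph{affine map} is a homomorphism followed by a translation.

\begin{proposition}\label{perm}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\mn{m_\omega}\le c$ for all $\omega\in\Omega$, and let $\nu$ be a
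mean on $\Omega$. Then $\gamma\m\nu_\omega[m_\omega(\gamma)]$ has norm at most
$c$. In particular, the bound $c$ is preserved by pointwise limits.
\item[(b)] If $\alpha:\Gamma'\to\Gamma$ is affine, then
$\mn{m\circ\alpha}\le\mn m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The left side of \eqref{norm} is a continuous convex function of finitely many
values of $m$. This gives (a). For (b), let $f=\sum x_k\,k$ be a polynomial on the
dual $G'$ of $\Gamma'$. Apply \eqref{norm} to
$t\mapsto\sum x_k\,k(s)\,\alpha(k)(t)$ and integrate the $p$-th powers over
$s\in G'$. For fixed $t$, this function of $s$ is a translate of $f$ times a
unimodular constant, and the same holds for its image and $T_{m\circ\alpha}f$.
\end{proof}

\begin{definition}
A function $m:\Gamma\to\C$ is \emph{$c$-admissible} if $\mn{m\circ\alpha}\le c$
for all $n$ and all affine maps $\alpha:\Z^n\to\Gamma$.
\end{definition}

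Multipliers of norm at most $c$ are $c$-admissible. Admissibility is preserved by
the operations of Proposition \ref{perm}, and it implies $\sup|m|\le c$.

For $m\in L_\infty(\R^d)$, let $\|m\|_{\mathcal M(\R^d)}$ be the norm of the
Fourier multiplier $T_m$ on $L_p(\R^d;X)$. We need the following form of
de Leeuw's theorem \cite{deL}.

\begin{proposition}\label{deleeuw}
If $\|m\|_{\mathcal M(\R^d)}\le c$, then $m$ coincides almost everywhere with a
$c$-admissible function on $\R^d$.
\end{proposition}

\begin{proof}
Put $u(y)=e^{-\eps|y|^2/p}$ and $v(y)=e^{-\eps|y|^2/p'}$. Then
$\|u\|_p\|v\|_{p'}=\int uv$, and
\[
 \int T_m(e^{i\xi\cdot}u)(y)\,e^{-i\xi\cdot y}v(y)\,dy
 =(m*\phi_\eps)(\xi)\int uv\qquad(\xi\in\R^d),
\]
where $\phi_\eps$ is a Gaussian approximate identity. Let $\alpha:\Z^n\to\R^d$
be affine. Take polynomials $f=\sum x_ke^{ik\cdot s}$ and
$g=\sum x_k'e^{-ik\cdot s}$ with values in $X$ and $X'$. Apply $T_m$ to
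$u(y)\sum x_ke^{ik\cdot s+i\alpha(k)\cdot y}$, pair the result with
$v(y)\sum x_k'e^{-ik\cdot s-i\alpha(k)\cdot y}$, and integrate over $s$. By
H\"older's inequality,
\[
 \Big|\sum_k(m*\phi_\eps)(\alpha(k))\,\langle x_k,x_k'\rangle\Big|
 \le c\,\|f\|_p\|g\|_{p'}.
\]
So $m*\phi_\eps$ is $c$-admissible. Since $m*\phi_{1/j}\to m$ almost everywhere,
the pointwise limit along a free ultrafilter is the required function.
\end{proof}

\section{Trigonometric and Walsh systems}

Let $\rr=\mn{\one_{\{k\ge0\}}}$, taken on $\Z$, be the norm of the Riesz
projection on $L_p(\T;X)$. Let $\uu$ be the least constant such that
\begin{equation}\label{mart}
 \Big\|\sum_{j=1}^n\theta_j\,d_j(\eps_1,\dots,\eps_{j-1})\,\eps_j\Big\|_p\le
 \uu\,\Big\|\sum_{j=1}^nd_j(\eps_1,\dots,\eps_{j-1})\,\eps_j\Big\|_p
\end{equation}
for all $n$, all $X$-valued functions $d_j$ of independent random signs, and all
$\theta_j\in\{0,1\}$.

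The constant $\uu$ is within a factor $2$ of the $UMD$ constant. Each of the
conditions $\rr<\infty$ and $\uu<\infty$ is equivalent to the $UMD$ property;
see \cite[Chapters 4 and 5]{HNVW}. Lorist and van Neerven \cite{LvN} have shown
that neither constant is bounded by a multiple of the other.

\begin{definition}
The \emph{basis constant} of an enumeration $(\gamma_n)$ of a countably infinite
abelian group $\Gamma$ is
\[
 \bb=\sup_n\mn{\one_{\{\gamma_1,\dots,\gamma_n\}}}.
\]
\end{definition}

By uniform boundedness, $\bb<\infty$ if and only if
$\sum_n\hat f(\gamma_n)\gamma_n$ converges in norm for every $f\in L_p(G;X)$.
The next estimates are well known.

\begin{proposition}\label{usual}
The enumeration $0,1,-1,2,-2,\dots$ of $\Z$ has $\bb\le2\rr$. The Paley
enumeration of the Walsh system has $\bb\le\uu$.
\end{proposition}

\begin{proof}
An interval is the difference of two half-lines. For the Walsh--Paley functions
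and $n=\sum n_j2^j$ with $n_j\in\{0,1\}$, we have
\[
 \sum_{k<n}\hat f(k)w_k=w_n\sum_jn_j\Delta_j(w_nf),
\]
where $\Delta_j$ is the dyadic martingale difference belonging to
$2^j\le k<2^{j+1}$. After multiplication by an additional independent sign, the
mean of $w_nf$ becomes a martingale difference too, and \eqref{mart} applies.
\end{proof}

\section{Main results}

A number $a$ is an \emph{essential cluster value} of a measurable function $m$ at
a point $h$ if, for every $\eps>0$, the set $\{|m-a|<\eps\}$ meets every
neighbourhood of $h$ in positive measure. Let $\osc(m,h)$ be the diameter of the
set of these values. A bounded function has oscillation zero everywhere exactly
when it coincides almost everywhere with a continuous function. We put
$1/\infty=0$.

\begin{theorem}\label{T1}
\leavevmode
\begin{enumerate}
\item[(a)] If $\|m\|_{\mathcal M(\R^d)}<\infty$, then
\[
 \osc(m,\xi)\le2\Big(\frac1\rr+\frac1\uu\Big)\|m\|_{\mathcal M(\R^d)}
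 \qquad\text{for all }\xi\in\R^d.
\]
\item[(b)] If $S\subset\R^d$ is measurable and neither $S$ nor its complement is
a null set, then $\|\one_S\|_{\mathcal M(\R^d)}\ge\rr$.
\end{enumerate}
\end{theorem}

Call a subset of $\Gamma$ \emph{periodic} if it is a union of cosets of a
subgroup of finite index. A subset has \emph{density zero} if every invariant
mean vanishes on it. For $\Gamma=\Z$ this is upper Banach density zero.

\begin{theorem}\label{T2}
Suppose that $X$ is not a $UMD$ space, and let $m$ be a multiplier on an abelian
group $\Gamma$. Then there is an almost periodic function $m_0$ with
$\mn{m_0}\le\mn m$ such that
\[
 M\big[\,|m-m_0|^2\,\big]=0\qquad\text{for every invariant mean }M.
\]
If $m=\one_A$, then $A$ differs from a periodic set by a set of density zero.
\end{theorem}

\begin{theorem}\label{T3}
Let $(p,X)$ be non-Hilbertian, $0<\delta<1$ and $0<c<\rr$. Then there is an $N$
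with the following property. If a finite set $A\subset\Z$ contains at least the
fraction $\delta$ of some arithmetic progression with at least $N$ terms, then
$\mn{\one_A}>c$.
\end{theorem}

\begin{theorem}\label{T4}
Let $(p,X)$ be non-Hilbertian. Every enumeration of a countably infinite abelian
group $\Gamma$ satisfies
\[
 \bb\ge\min\{\rr,\uu\}.
\]
If $\Gamma$ has an element of infinite order, then $\bb\ge\rr$. If $\Gamma$ has
exponent $2$, then $\bb\ge\uu$.
\end{theorem}

By Proposition \ref{usual}, the usual order of the trigonometric system is
therefore optimal up to a factor $2$, and the Paley order of the Walsh system is
optimal.

Spaces isomorphic to a Hilbert space are $UMD$ spaces. In a $UMD$ space,
half-spaces and half-lines are multipliers. So the theorems yield the following
characterization.

\begin{corollary}
For every Banach space $X$, every $p\in(1,\infty)$ and every $d\ge1$, the
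following are equivalent:
\begin{enumerate}
\item $X$ is a $UMD$ space.
\item Some Fourier multiplier of $L_p(\R^d;X)$ does not coincide almost
everywhere with a continuous function.
\item There is a set $A\subset\Z$ with $\mn{\one_A}<\infty$ that is not periodic
up to a set of density zero.
\item For some infinite compact metrizable abelian group $G$ and some enumeration
of its characters, the Fourier series of every $f\in L_p(G;X)$ converges in norm.
\end{enumerate}
\end{corollary}

\begin{remark}
Equality holds in Theorem \ref{T1}(b) for half-spaces, by the usual transference
\cite[Section 5.7]{HNVW}. For $d\ge2$, part (a) is optimal up to an absolute
factor for every $X$. Indeed, a half-space has oscillation $1$ and norm $\rr$,
while $(\xi_1^2-\xi_2^2)/(\xi_1^2+\xi_2^2)$ has oscillation $2$ and norm at most
$2\uu$ by \cite{GMS}.

For $X=\C$ we have $\rr=1/\sin(\pi/p)$ by \cite{HV}. This number is thus a lower
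bound for the norm of every nontrivial idempotent multiplier of $L_p(\R^d)$, and
for the basis constant of every rearrangement of the trigonometric system in
$L_p$.
\end{remark}

\begin{remark}
For $X=\ell_1$ the multipliers are Fourier--Stieltjes transforms. Theorem
\ref{T2} then reduces to Wiener's lemma and a weak form of Cohen's idempotent
theorem \cite{Coh}. In general, the set of density zero can be infinite even on
$\Z$: lacunary sets are multipliers for all $K$-convex spaces \cite{PW}, and
these need not be $UMD$ spaces.

The Walsh case of Theorem \ref{T4} is also accessible through the Ramsey theorem
for ordered cubes \cite{NPRV}. The example in \cite{DEGS} shows that there is no
such theorem for progressions.
\end{remark}

\begin{remark}
The number $N$ in Theorem \ref{T3} comes from compactness, and we give no bound
for it. We do not know whether the factor $2$ for the trigonometric system can be
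removed. If $p=2$ and $X$ is isomorphic to a Hilbert space, all enumerations
converge, but we do not prove the numerical lower bounds in that case.
\end{remark}

\section{Proof of Theorem \ref{T1}}

Let $z_1,\dots,z_n$ be the coordinates on $\T^n$. We consider sums
\begin{equation}\label{stein}
 f=\sum_{j=1}^n(u_jz_j+v_j\bar z_j),
\end{equation}
where $u_j$ and $v_j$ are $X$-valued trigonometric polynomials in
$z_1,\dots,z_{j-1}$. A set $\mathcal C\subset\C^2$ is \emph{$c$-bounded} if
\[
 \Big\|\sum_{j=1}^n(a_ju_jz_j+a_j'v_j\bar z_j)\Big\|_p\le c\,\|f\|_p
\]
for all such sums and all choices of $(a_j,a_j')\in\mathcal C$.

\begin{lemma}\label{walk}
Let $\mathcal C$ be $c$-bounded.
\begin{enumerate}
\item[(a)] If $(a,a')\in\mathcal C$, then
$\mn{a\one_{\{k\ge0\}}+a'\one_{\{k<0\}}}\le c$ on $\Z$.
\item[(b)] If $(a,a),(b,b)\in\mathcal C$, then \eqref{mart} holds with the
constant $c$ for all $\theta_j\in\{a,b\}$.
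\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functions $\sum x_kz^k$ and $\sum x_kz^{2k+1}$ have equal norms. Write
the second one as $F_+(z)+F_-(\bar z)$, with polynomials $F_\pm$ vanishing at
$0$. For $0<\eps\le\frac12$ define
\[
 w_0=0,\qquad w_j=w_{j-1}+\Delta_j,\qquad \Delta_j=\eps(1-|w_{j-1}|^2)z_j.
\]
This is a martingale in the closed unit disc, so it converges almost surely. Its
increments tend to zero, and hence the limit lies on $\T$. By rotation
invariance, the limit is uniformly distributed.

We have
\[
 F_+(w_n)=\sum_{j\le n}F_+'(w_{j-1})\Delta_j+E_n.
\]
Here $(E_n)$ is a martingale in a fixed finite-dimensional space, because its
$j$-th increment is a sum of terms $F_+^{(l)}(w_{j-1})\Delta_j^l/l!$ with
$l\ge2$. This increment has norm at most $C\eps|\Delta_j|$. Apply Burkholder's
square function inequalities to the coordinates of $E_n$ and to $w_n$. They give
$\|E_n\|_p\le C'\eps$, with $C'$ independent of $n$ and $\eps$. The same holds
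for $F_-(\bar w_n)$.

The two main terms together form a sum \eqref{stein}. Therefore
\[
 \|aF_+(w_n)+a'F_-(\bar w_n)\|_p\le c\,\|F_+(w_n)+F_-(\bar w_n)\|_p+C''\eps .
\]
Let $n\to\infty$ and then $\eps\to0$.

(b) Put $y_0=0$ and $y_l=y_{l-1}+\frac12(1-y_{l-1}^2)\operatorname{Re}z_l$. This
martingale stays in $[-1,1]$. Its limit has mean zero and values $\pm1$, since
$|\operatorname{Re}z_l|\ge\frac12$ infinitely often. Extend each $d_j$ in
\eqref{mart} to a polynomial, and replace $\eps_j$ by a copy of $y_L$ built on the
$j$-th block of $L$ consecutive coordinates. The result has the form
\eqref{stein}. Use the pair $(\theta_j,\theta_j)$ throughout the $j$-th block,
and let $L\to\infty$.
\end{proof}

Now let $\pi:\Gamma\to H$ be a homomorphism with dense range in a topological
abelian group, and let $m$ be a bounded function on $\Gamma$.

\begin{definition}
A pair $(a,a')$ is \emph{attainable} at $h\in H$ if the following holds. For every
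$\eps>0$ and every neighbourhood $V$ of $0$, there are a mean $\nu$ on $\Gamma$
concentrated on $\pi^{-1}(V)$ and a neighbourhood $W$ of $0$ such that
\[
 \big|\nu_\gamma[m(x+\gamma)]-a\big|<\eps\quad\text{and}\quad
 \big|\nu_\gamma[m(x-\gamma)]-a'\big|<\eps
\]
whenever $\pi(x)\in h+W$.
\end{definition}

By reflecting and averaging means, we see that the set of attainable pairs is
convex and invariant under $(a,a')\mapsto(a',a)$.

\begin{lemma}\label{pattern}
If $m$ is $c$-admissible, then the set of pairs attainable at a given point $h$
is $c$-bounded.
\end{lemma}

\begin{proof}
Fix a sum \eqref{stein}, attainable pairs $(a_j,a_j')$, and $\eps>0$. The last
nonzero coordinate of every frequency $k\in\Z^n$ of $f$ is $\pm1$. Let $R\ge1$ be
an integer that bounds all coordinates of these frequencies in modulus.

We choose neighbourhoods and means downwards, starting with $V_n=H$. Given $V_j$,
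take $\nu^j$ and $W_j$ for $(a_j,a_j')$, $V_j$ and $\eps$, as in the definition.
Then take a symmetric neighbourhood $V_{j-1}\subset V_j$ of $0$ whose $nR$-fold
sum lies in $W_j$. Finally, take $x\in\Gamma$ with $\pi(x)\in h+V_0$, and put
\[
 \tilde m(k)=\nu^1_{\gamma_1}\Big[\cdots\nu^n_{\gamma_n}
 \big[m(x+k_1\gamma_1+\dots+k_n\gamma_n)\big]\cdots\Big].
\]
By Proposition \ref{perm}(a), $\mn{\tilde m}\le c$.

Let $k$ be a frequency of $f$ with last nonzero coordinate $k_j$. The means with
index greater than $j$ have no effect. If $\pi(\gamma_i)\in V_i$ for all $i<j$,
then
\[
 \pi\Big(x+\sum_{i<j}k_i\gamma_i\Big)\in h+W_j.
\]
So $\tilde m(k)$ is within $\eps$ of $a_j$ if $k_j=1$, and within $\eps$ of
$a_j'$ if $k_j=-1$. Apply $\tilde m$ to $f$ and let $\eps\to0$.
\end{proof}

\begin{proposition}\label{jump}
Let $m$ be $c$-admissible, and consider pairs attainable at one point.
\begin{enumerate}
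\item[(a)] If $(1,0)$ or $(0,1)$ is attainable, then $\rr\le c$.
\item[(b)] If $(0,0)$ and $(1,1)$ are attainable, then $\uu\le c$.
\item[(c)] If $(a,a')$ and $(b,b')$ are attainable, then
$|a-b|\le2c\,(1/\rr+1/\uu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a) and (b) follow from Lemmas \ref{walk} and \ref{pattern}. For (c), note
that all four numbers have modulus at most $c$. Subtracting the constant $a'$ in
Lemma \ref{walk}(a) gives $|a-a'|\le2c/\rr$. Likewise $|b-b'|\le2c/\rr$.

Put $a_0=(a+a')/2$ and $b_0=(b+b')/2$. The pairs $(a_0,a_0)$ and $(b_0,b_0)$ are
attainable. Subtracting $b_0$ in Lemma \ref{walk}(b) gives
$|a_0-b_0|\le2c/\uu$. Finally,
\[
 |a-b|\le\tfrac12|a-a'|+|a_0-b_0|+\tfrac12|b-b'|.\qedhere
\]
\end{proof}

In the rest of this section $H$ is a second countable locally compact abelian
group, $\Gamma=H$, and $\pi$ is the identity. A \emph{cluster pair} of a bounded
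measurable function $m$ at $h$ is an essential cluster value of
$y\mapsto(m(h+y),m(h-y))$ at $0$. By compactness, every essential cluster value
of $m$ at $h$ is the first coordinate of a cluster pair.

\begin{lemma}\label{cluster}
Every cluster pair at $h$ is attainable at $h$.
\end{lemma}

\begin{proof}
Given $V$ and $\eps$, choose $E\subset V$ of finite positive measure on which
$(m(h+y),m(h-y))$ is within $\eps/2$ of the pair. By the Hahn--Banach theorem,
averaging over $E$ extends to a mean $\nu$. The functions
$x\mapsto\nu_y[m(x\pm y)]$ are convolutions of a bounded function with an
integrable one, so they are continuous. This provides $W$.
\end{proof}

\begin{proposition}\label{lines}
Let $m$ be a measurable $c$-admissible function on $H$ with values in $\{0,1\}$
almost everywhere, and let $c<\rr$. Then for every continuous homomorphism
$\omega:\R\to H$ and every $s\in\R$, we have $m(\cdot+\omega(s))=m$ almost
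everywhere.
\end{proposition}

\begin{proof}
First let $H=\R$. By Lemma \ref{cluster} and Proposition \ref{jump}(a), neither
$(1,0)$ nor $(0,1)$ is a cluster pair at any point $h$. Hence $m(h+y)=m(h-y)$ for
almost all $y$ in a neighbourhood of $0$, which depends on $h$. A primitive $F$
of $m$ therefore satisfies
\[
 F(h+y)+F(h-y)-2F(h)=0
\]
for all small $y$. By Schwarz's theorem, a continuous function whose second
symmetric derivative vanishes everywhere is affine. So $m$ is almost everywhere
constant.

In general, for almost every $x\in H$ the function $s\mapsto m(x+\omega(s))$
satisfies the hypotheses on $\R$. Thus $m(x+\omega(s))=m(x+\omega(s'))$ for almost
all $(x,s,s')$. Translation is continuous in $L_1^{\rm loc}(H)$, and the
assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take the admissible representative from Proposition \ref{deleeuw}. Part (a)
follows from Lemma \ref{cluster} and Proposition \ref{jump}(c). If
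$\|\one_S\|_{\mathcal M(\R^d)}<\rr$, then $\one_S$ is invariant under all
translations by Proposition \ref{lines}. This proves (b).
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $m$ be a bounded function on $\Gamma$ and $M$ an invariant mean. By Bochner's
theorem there is a positive measure $\sigma$ on $G$ such that
\begin{equation}\label{spectral}
 M_b\big[m(b+\gamma)\overline{m(b+\gamma')}\big]
 =\int_G\gamma(s)\overline{\gamma'(s)}\,d\sigma(s).
\end{equation}
We call it the \emph{spectral measure} of $m$. Its total mass is $M[|m|^2]$. The
next lemma is the only place where the non-Hilbertian hypothesis enters.

\begin{lemma}\label{atoms}
Let $(p,X)$ be non-Hilbertian and $c,\eps>0$. There is an $\eta>0$ such that
\[
 \sigma\big(\{s\in G:\sigma(\{s\})<\eta\}\big)\le\eps
\]
for all $\Gamma$, all invariant means $M$, and all $m$ with $\mn m\le c$. In
particular, the spectral measures of multipliers are purely atomic.
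\end{lemma}

\begin{proof}
By duality, $m$ also has norm at most $c$ for $(p',X')$. If $X$ and $X'$ both
have type $2$, then $X$ is isomorphic to a Hilbert space by Kwapie\'n's theorem
\cite{Kwa}. So we may assume that either $p<2$, or $p=2$ and $X$ does not have
type $2$.

Let $g,g_1,g_2,\dots$ be independent complex Gaussian variables with
$\E|g|^2=1$. In both cases there are $x_1,\dots,x_n\in X$ such that
\begin{equation}\label{notype}
 \frac12\Big(\frac\eps2\Big)^{p/2}\,
 \E\Big\|\frac1{\sqrt n}\sum_{i=1}^ng_ix_i\Big\|^p>
 \frac{c^p}n\sum_{i=1}^n\|x_i\|^p .
\end{equation}
For $p<2$, take $n$ large and only one nonzero vector. We show that
$\eta=\eps/(8n^2)$ has the required property.

Let $f=\sum y_\gamma\gamma$ be a polynomial with values in the span of the $x_i$,
and let $\lambda$ be a finitely supported probability on $\Gamma$. With
independent copies $g_b$ of $g$, put
\[
 F(t)=\sum_b\lambda(b)^{1/2}g_b\,b(t)f(t).
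\]
For fixed $t$, the vector $F(t)$ is distributed as $g\,f(t)$. The vector $T_mF(t)$
is distributed as $\sum\xi_\gamma y_\gamma\gamma(t)$, where $(\xi_\gamma)$ is a
circular complex Gaussian family with
\[
 \E\,\xi_\gamma\overline{\xi_{\gamma'}}
 =\sum_b\lambda(b)\,m(b+\gamma)\overline{m(b+\gamma')}.
\]
Apply \eqref{norm} to $F$, take expectations, and let $\lambda$ tend to $M$. In
view of \eqref{spectral} and $\E|g|^p\le1$, we obtain
\begin{equation}\label{gauss}
 \int_G\E\Big\|\int_Gf(t+s)\,dW(s)\Big\|^p\,dt\le c^p\int_G\|f(t)\|^p\,dt,
\end{equation}
where $W$ is complex white noise with control measure $\sigma$. Since $p\le2$
and the range is finite-dimensional, both sides are continuous in the $L_2(G)$
norm of $f$. So \eqref{gauss} extends to simple Baire functions.

Let $\sigma'$ be the restriction of $\sigma$ to the set in the statement. Suppose
that its mass $\kappa$ exceeds $\eps$. Inequality \eqref{gauss} remains true with
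$\sigma'$ in place of $\sigma$, since this only removes an independent symmetric
summand. By compactness, $G$ has a finite Baire partition $(Q_l)$ such that
$\sigma'(Q_l-t)<\eta$ for all $l$ and $t$.

Let $f=x_{i(l)}$ on $Q_l$, where the $i(l)$ are independent and uniform in
$\{1,\dots,n\}$. The stochastic integral is then distributed as
$\sum_i\kappa_i(t)^{1/2}g_ix_i$, where
\[
 \kappa_i(t)=\sum_{l:\,i(l)=i}\sigma'(Q_l-t).
\]
Each $\kappa_i(t)$ has mean $\kappa/n$ and variance at most $\eta\kappa/n$. By
Chebyshev's inequality, for fixed $t$, the probability that some $\kappa_i(t)$ is
less than $\kappa/(2n)$ is at most $4n^2\eta/\kappa\le\frac12$. Average
\eqref{gauss} over the $i(l)$ and use the contraction principle. The result
contradicts \eqref{notype}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\pi:\Gamma\to H$ be the Bohr compactification. Every invariant mean $M$
satisfies $M[\phi\circ\pi]=\int_H\phi$ for $\phi\in C(H)$. Hence there is a
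function $m_M\in L_\infty(H)$ with
\[
 M[m\cdot(\phi\circ\pi)]=\int_Hm_M\,\phi\qquad(\phi\in C(H)).
\]
For a continuous probability density $w$ on $H$, consider the mean
$\nu[v]=M[v\cdot(w\circ\pi)]$. It is concentrated on $\pi^{-1}(\{w>0\})$. If
$\check M$ is the reflection of $M$, then
\begin{equation}\label{smooth}
\begin{aligned}
 \nu_\gamma[m(x+\gamma)]&=\int_Hm_M(\pi(x)+y)\,w(y)\,dy,\\
 \nu_\gamma[m(x-\gamma)]&=\int_Hm_{\check M}(\pi(x)-y)\,w(y)\,dy .
\end{aligned}
\end{equation}
The right sides are continuous functions of $\pi(x)$.

Let $a$ be an essential cluster value of $m_M$ at $h\in H$. We can choose $w$
with arbitrarily small support about $0$ so that $\int m_M(h+y)w(y)\,dy$ is
arbitrarily close to $a$. Let $a'$ be a cluster point of the corresponding
numbers $\int m_{\check M}(h-y)w(y)\,dy$. Then $(a,a')$ is attainable at $h$.

Since $\rr=\uu=\infty$, Proposition \ref{jump}(c) shows that $a$ depends only on
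$h$. In particular, it does not depend on $M$. So there is a single function
$\psi\in C(H)$ such that $m_M=\psi$ almost everywhere for all $M$. Put
$m_0=\psi\circ\pi$. By \eqref{smooth}, $m_0$ is a uniform limit of averages of
translates of $m$. Thus $\mn{m_0}\le\mn m$.

Put $v=m-m_0$, and fix $s\in G$. Every invariant mean vanishes on
$\gamma\mapsto v(\gamma)\overline{\gamma(s)}$. It follows that, along a F\o lner
net $(\Phi)$,
\[
 \sup_b\Big|\frac1{|\Phi|}\sum_{\gamma\in\Phi}v(b+\gamma)\overline{\gamma(s)}\Big|
 \longrightarrow0 .
\]
Otherwise, averages over suitable translates $b+\Phi$ would cluster at an
invariant mean that does not vanish on this function.

Let $\sigma$ be the spectral measure of $v$ for any invariant mean $M$. By
\eqref{spectral},
\[
 \sigma(\{s\})\le\int_G\Big|\frac1{|\Phi|}\sum_{\gamma\in\Phi}
 \gamma(t)\overline{\gamma(s)}\Big|^2d\sigma(t)
 =M_b\bigg[\Big|\frac1{|\Phi|}\sum_{\gamma\in\Phi}
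 v(b+\gamma)\overline{\gamma(s)}\Big|^2\bigg].
\]
Hence $\sigma$ has no atoms. As $X$ is not a $UMD$ space, $(p,X)$ is
non-Hilbertian, and $\sigma$ is purely atomic by Lemma \ref{atoms}. Therefore
$M[|v|^2]=\sigma(G)=0$.

If $m=\one_A$, then $\int_H|\psi^2-\psi|=M[|m_0^2-m_0|]=0$. So $\psi$ is the
indicator of an open and closed subset of $H$. Such a set is a finite union of
cosets of an open subgroup, and its preimage in $\Gamma$ is periodic.
\end{proof}

\section{Proof of Theorems \ref{T3} and \ref{T4}}

Throughout this section $(p,X)$ is non-Hilbertian.

\begin{lemma}\label{approx}
For $c,\eps>0$ there is a $D$ with the following properties. In both parts, $Q$
is a linear combination of $D$ characters of $\Gamma$ with coefficients of modulus
at most $9c$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is finite and $\mn m\le9c$, then
$\sum_\Gamma|m-Q|^2\le\eps|\Gamma|$ for some $Q$.
\item[(b)] If $\Gamma=\Z$, $\mn m\le c$ and $N\ge1$, then
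$\sum_{|n|\le N}|m(n)-Q(n)|^2\le4\eps N$ for some $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $m(\gamma)=\sum_{s\in G}k(s)\gamma(s)$. The spectral measure is
$\sum|k(s)|^2\delta_s$, and its mass is at most $81c^2$. Take $\eta$ from Lemma
\ref{atoms}, and keep the terms with $|k(s)|^2\ge\eta$. There are at most
$81c^2/\eta$ of them.

(b) Let $V=2F_{2N}-F_N$ be the de la Vall\'ee Poussin kernel, where $F_N$ is the
Fej\'er kernel. Then $\hat V(n)=1$ for $|n|\le N$, and $\hat V(n)=0$ for
$|n|\ge2N$. With $t_l=2\pi l/(4N)$, we have
\[
 \|V\|_{L_1(\T)}\le3\quad\text{and}\quad
 \frac1{4N}\sum_{l=1}^{4N}|V(t-t_l)|\le3 .
\]
So the kernel $V(t-t_l)$ defines an operator $J$ from
$L_p(\Z/4N\Z;X)$ to $L_p(\T;X)$ and an operator $J^*$ in the opposite direction,
both of norm at most $3$. The operator $J^*T_mJ$ is a multiplier on $\Z/4N\Z$ of
norm at most $9c$. Its symbol is
\[
 k\longmapsto\sum_{n\equiv k\ (\mathrm{mod}\ 4N)}\hat V(n)^2m(n),
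\]
which equals $m(k)$ for $|k|\le N$. Now apply (a).
\end{proof}

We treat two situations together. In both, $A_j\subset\Gamma_j$,
$\mn{\one_{A_j}}\le c$, and $\tau_j:\Gamma_j\to\R$ is a homomorphism.
\begin{itemize}
\item[(F)] $\Gamma_j$ is finite, $N_j=|\Gamma_j|$, and $\tau_j=0$.
\item[(Z)] $\Gamma_j=\Z$, $N_j\to\infty$ is a sequence of positive integers, and
$\tau_j(n)=n/N_j$.
\end{itemize}

\begin{lemma}\label{limit}
After passing to a subsequence, there are homomorphisms
$\pi_j:\Gamma_j\to\R\times\T^{\N}$ with first coordinate $\tau_j$, a closed
subgroup $H$ with a Haar measure $\lambda$, and a measurable $c$-admissible
function $m$ on $H$ with the following properties. The function $m$ takes only
the values $0$ and $1$ almost everywhere. Every $h\in H$ is the limit of a
sequence $\pi_j(\gamma_j)$. Finally, in the vague topology,
\[
 \lambda_j:=\frac1{N_j}\sum_{\gamma\in\Gamma_j}\delta_{\pi_j(\gamma)}\to\lambda
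 \quad\text{and}\quad
 \lambda_j':=\frac1{N_j}\sum_{\gamma\in A_j}\delta_{\pi_j(\gamma)}\to m\lambda .
\]
\end{lemma}

\begin{proof}
For each $s\in\N$, Lemma \ref{approx} gives linear combinations $Q_{j,s}$ of
$D_s$ characters, with coefficients bounded by $9c$, such that
\begin{equation}\label{close}
 \frac1{N_j}\sum_{|\tau_j(\gamma)|\le s}
 |\one_{A_j}(\gamma)-Q_{j,s}(\gamma)|^2\le\frac1s .
\end{equation}
The number $D_s$ does not depend on $j$. Use these characters as the remaining
coordinates of $\pi_j$, with the same $D_s$ coordinates reserved for $s$ for
every $j$.

Pass to a subsequence along which all coefficients converge, and along which
$\lambda_j\to\lambda$ and $\lambda_j'\to m\lambda$ with $0\le m\le1$. Then
$Q_{j,s}-Q_s\circ\pi_j\to0$ uniformly, for certain continuous functions $Q_s$ on
$\R\times\T^\N$.

Let $H$ be the support of $\lambda$. Every $h\in H$ is the limit of a sequence
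$\pi_j(\gamma_j)$. Since $\lambda_j$ is invariant under $\pm\pi_j(\gamma_j)$, the
measure $\lambda$ is invariant under $\pm h$. Hence $H$ is a closed subgroup and
$\lambda$ is a Haar measure on it.

Let $0\le\phi\le1$ be continuous with compact support. For large $s$,
\eqref{close} gives
\[
 \int\phi\,\big(m\,|1-Q_s|^2+(1-m)\,|Q_s|^2\big)\,d\lambda\le\frac1s .
\]
The expression in parentheses is at least $m(1-m)$. So $m\in\{0,1\}$ almost
everywhere.

It remains to choose an admissible representative. Let $\phi\ge0$ be continuous
with compact support and $\int\phi\,d\lambda=1$. If $\pi_j(\gamma_j)\to h\in H$,
then
\[
 m_\phi(h):=\int m(h+y)\phi(y)\,d\lambda(y)
 =\lim_j\frac1{N_j}\sum_{b\in\Gamma_j}\one_{A_j}(\gamma_j+b)\,\phi(\pi_j(b)).
\]
The weights on the right are nonnegative, and their sum tends to $1$. Given an
affine map $k\mapsto h_0+\sum k_ih_i$, approximate each $h_i$ in this way.
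Proposition \ref{perm} then shows that $m_\phi$ is $c$-admissible. Choose a
sequence of functions $\phi$ for which $m_\phi\to m$ almost everywhere, and
replace $m$ by the pointwise limit along a free ultrafilter.
\end{proof}

The density of a finite set may fall to zero so slowly that no single scale shows
a change. The next proposition avoids this difficulty by allowing the difference
of the progression to grow. By the \emph{density} of $A$ on a finite progression
we mean the fraction of its terms that belong to $A$.

\begin{proposition}\label{double}
Let $0<\delta<1$ and $0<c<\rr$. There is an $N_0$ such that the following holds.
Suppose that $\mn{\one_A}\le c$, and that $A\subset\Z$ has density at least
$\delta$ on a progression with $N\ge N_0$ terms. Then $A$ has density at least
$\delta$ on a progression with $2N$ terms.
\end{proposition}

\begin{proof}
Suppose not. By Proposition \ref{perm}(b), there are sets $A_j$ and integers
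$N_j\to\infty$ such that $\mn{\one_{A_j}}\le c$ and
$|A_j\cap[0,N_j)|\ge\delta N_j$, while $A_j$ has density less than $\delta$ on
every progression with $2N_j$ terms. Apply Lemma \ref{limit} in situation (Z).

Let $\tau:H\to\R$ be the first coordinate, and let $K$ be its compact kernel. The
map $\tau$ is proper and sends $\lambda$ to Lebesgue measure, so it is onto. Its
dual embeds $\R$ as an open subgroup of $\hat H$. This subgroup is divisible, and
hence a direct summand. We may therefore identify $H$ with $\R\times K$, in such
a way that $\tau(t,x)=t$ and $d\lambda=dt\,dx$, where $dx$ is the Haar
probability of $K$.

By Proposition \ref{lines}, $m$ does not depend on $t$. Moreover,
$\int_Km\,dx\ge\delta$.

Let $\chi\in\hat K$ have infinite order. Since $\R$ is divisible, some
homomorphism $\hat K\to\R$ sends $\chi$ to $1$. By duality there is a continuous
homomorphism $\omega:\R\to K$ with $\chi(\omega(s))=e^{is}$. Proposition
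\ref{lines} now gives $\hat m(\chi)=0$.

So only characters of finite order occur in $m$. Consequently, $m$ is the limit in
$L_2(K)$ of its averages over the cosets of open subgroups. As $m$ is a nonzero
indicator and $\delta<1$, there are an open subgroup $K_1$ and a coset $x_1+K_1$
on which the average of $m$ exceeds $\delta$. Let $q$ be the index of $K_1$.

The indicator of $\R\times(x_1+K_1)$ is a linear combination of characters $\chi$
of $H$ with $\chi^q=1$. Extend each of them to a character of $\R\times\T^\N$,
and let $\Psi$ be the resulting linear combination. For any one of these
characters, write $\chi(\pi_j(n))=e^{in\alpha_j}$. Then
\[
 \frac1{N_j}\sum_{0\le n<N_j}e^{inq\alpha_j}\longrightarrow
 \int_{[0,1]\times K}\chi^q\,d\lambda=1 .
\]
This forces $N_j\operatorname{dist}(q\alpha_j,2\pi\Z)\to0$. Hence, along a further
subsequence, there is a $q$-periodic function $B$ on $\Z$ such that
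\[
 \sup_{0\le n<2qN_j}|\Psi(\pi_j(n))-B(n)|\longrightarrow0 .
\]
Since $\Psi^2=\Psi$ on $H$, we have $B^2=B$. Vague convergence now yields
\[
 \frac{\sum_{0\le n<2qN_j}\one_{A_j}(n)B(n)}{\sum_{0\le n<2qN_j}B(n)}
 \longrightarrow
 \frac{\int_{[0,2q]\times K}m\Psi\,d\lambda}{\int_{[0,2q]\times K}\Psi\,d\lambda}
 >\delta .
\]
The set $\{0\le n<2qN_j:B(n)=1\}$ is a disjoint union of progressions with
difference $q$ and $2N_j$ terms. For large $j$, the set $A_j$ has density greater
than $\delta$ on one of them. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $N=N_0$ from Proposition \ref{double}. If $\mn{\one_A}\le c$, then repeated
application of that proposition shows that $A$ has density at least $\delta$ on
arbitrarily long progressions. Hence $A$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We may assume that $\bb<\infty$. Suppose first that $\gamma\in\Gamma$ has infinite
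order. The sets
\[
 \big\{k\in\Z:k\gamma\in\{\gamma_1,\dots,\gamma_n\}\big\}
\]
are finite and exhaust $\Z$. Their indicators have norm at most $\bb$, by
Proposition \ref{perm}(b). Theorem \ref{T3} gives $\bb\ge\rr$.

Otherwise $\Gamma$ is a torsion group. It then contains finite subgroups
$\Gamma_j$ with $|\Gamma_j|\to\infty$. The enumeration adds one element at a time.
So some initial segment meets $\Gamma_j$ in a set $A_j$ with
$\lfloor|\Gamma_j|/\sqrt2\rfloor$ elements, and $\mn{\one_{A_j}}\le\bb$.

Apply Lemma \ref{limit} in situation (F). We obtain a compact group $H$ with Haar
probability $\lambda$ and a $\bb$-admissible function $m$, which is almost
everywhere an indicator and satisfies $\int m\,d\lambda=1/\sqrt2$.

An open and closed subset of $H$ is a finite union of cosets of an open subgroup,
so its measure is rational. Hence $m$ does not coincide almost everywhere with a
continuous function. At some point $h$, therefore, both $0$ and $1$ are essential
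cluster values of $m$. Either $(1,0)$ or $(0,1)$ is a cluster pair at $h$, or
both $(0,0)$ and $(1,1)$ are. By Lemma \ref{cluster} and Proposition \ref{jump},
we get $\bb\ge\rr$ in the first case and $\bb\ge\uu$ in the second.

If $\Gamma$ has exponent $2$, then $2y=0$ for all $y\in H$. Thus $h+y=h-y$, and
only the second case can occur.
\end{proof}

\end{document}
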